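# The Gaussian Free Field in the Five-Vertex Model and in the Conditioned Exclusion Process

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. The conditioned exclusion model. 3. The five-vertex model. 4. Notations, sum rules and determinant identities. 5. The volume of the double cone. 6. The multi-time distribution. 7. Asymptotics of the distribution. 8. Identification with the free field.

**Abstract.** We study two interacting systems on a cylinder: the totally asymmetric exclusion process conditioned on an enhanced current, and the five-vertex model with corner weight $r<1$. At every density and at every bias or field in the liquid phase, we show that the height correlations at macroscopically separated times converge to those of a Gaussian free field with explicit stiffness and complex structure. Neither model is assumed to be close to a free-fermion point. The left and right eigenfunctions of both models are weighted volumes of cones of interlacing arrays. Gluing two such cones into a double cone turns the law of the heights into a sum of Cauchy determinants, which can be analysed completely.

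## 1. Introduction

Since Kenyon's work [K], the height functions of many dimer models are known to fluctuate like a Gaussian free field. The same is expected in the rough phase of interacting vertex models, but few cases are proved. Giuliani, Mastropietro and Toninelli [GMT] treat small perturbations of dimers. Duminil-Copin, Kozlowski, Lammers and Manolescu [DKLM] treat the six-vertex model at zero slope for $-1\le\Delta\le-1/2$. For the five-vertex model, the Bethe ansatz has given the phase diagram [NK], and the surface tension and limit shapes [GKW, KP]. To our knowledge its fluctuations have remained open.

The same question arises in non-equilibrium physics. Derrida and Lebowitz [DL] computed the large deviations of the current in the totally asymmetric simple exclusion process (TASEP). Conditioned on a current above the typical one, the process is expected to leave the KPZ class and become conformally invariant; see Spohn [Sp], Jack, Thompson and Sollich [JTS], and Karevski and Schütz [KS]. Exact confirmations concern the limit of infinite bias, where the process is free-fermionic [PSS, KS].

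In this paper we prove these predictions for the correlation functions on the cylinder. We derive one identity in the proof using the double cone of Adler and van Moerbeke [AvM]. They couple two interlacing cones along their edges, observe that the result is a single interlacing array, and compute its volume as one determinant. Here the common edge is the configuration of the interacting system, and the two cones are its left and right eigenfunctions.

Both models have $N$ particles on $\mathbb Z/L\mathbb Z$, with $\rho=N/L$ in a compact subset of $(0,1)$.

**I. TASEP with an enhanced current.** Each particle jumps to the right at rate one when the next site is empty. Given $\gamma>0$, weight the trajectories on $[-T,T]$ by $e^{\gamma J}$, where $J$ is the total number of jumps, and let $T\to\infty$. The resulting stationary process is the usual description of TASEP conditioned on a large current.

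**II. The five-vertex model.** Consider $N$ vertex-disjoint paths going up and left on the infinite cylinder $\mathbb Z/L\mathbb Z\times\mathbb Z$. Each corner has weight $r\in(0,1)$ and each horizontal edge has weight $b>0$. The row index is the time $t$. We assume that we are in the liquid phase, $b(1-r^2)<1$, and set
$$e^{-\gamma}=b(1-r^2),\qquad \sigma=r^2/(1-r^2).$$

In both models, lift the particles to $\mathbb Z$ and label them in increasing order. The height $H(x,t)$ is the label of the last particle at or to the left of $x$ at time $t$. Let $h$ be $H$ minus its mean. Only differences of $h$ are defined.

To describe the limit, put for $0<\theta<\pi$
$$R(\theta)=\frac{(\sin\rho\theta)^{\rho}(\sin(1-\rho)\theta)^{1-\rho}}{\sin\theta},\qquad w_F=-1+e^{i\rho\theta}\,\frac{\sin(1-\rho)\theta}{\sin\theta}.$$
The function $R$ increases from $R(0)=\rho^\rho(1-\rho)^{1-\rho}$ to $\infty$. Define $\theta=\theta(\rho,\gamma)$ by
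$$\gamma=\frac1\pi\int_0^\theta\vartheta\,d\log R(\vartheta).\tag{1.1}$$
Let $f(w)=w$ in model I and $f(w)=\log\frac{w}{w-\sigma}$ in model II, and set
$$j=\frac{\operatorname{Im}f(w_F)}{\theta},\qquad c=-i\,\frac{w_F(1+w_F)f'(w_F)+j}{w_F+\rho},\qquad L_*=\frac{L\,|w_F+\rho|\operatorname{Im}w_F}{\pi|w_F(1+w_F)|}.$$
The number $j$ is the asymptotic current, and we will see that $\operatorname{Re}c>0$. For $P=(x,t)$ and $P'=(x',t')$ put
$$d(P,P')=\Big|2\sin\frac{\pi\big(x-x'-ic(t-t')\big)}{L}\Big|.$$
The limit is the Gaussian free field on the cylinder with covariance $-\frac1{2\theta^2}\log d(P,P')$.

Fix $\varepsilon>0$. We call points $P_k=(x_k,t_k)$, $1\le k\le m$, *separated* if $|x_k|\le L$ and $\varepsilon L\le|t_k-t_l|\le L/\varepsilon$ for $k\ne l$. The three theorems below hold for both models, uniformly over separated points, with some $\delta>0$ depending on the number of points.

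**Theorem 1.1.** *There is $\alpha_0>0$ such that, for real $\alpha_k$ with $\sum\alpha_k=0$ and $|\alpha_k|\le\alpha_0$,*
$$\mathbb E\,e^{i\sum_k\alpha_kh(P_k)}=\prod_{k=1}^m\mathcal K(\alpha_k)L_*^{-\alpha_k^2/4\theta^2}\prod_{k<l}d(P_k,P_l)^{\alpha_k\alpha_l/2\theta^2}\;\big(1+O(L^{-\delta})\big).\tag{1.2}$$
*Here, with $G$ the Barnes function,*
$$\mathcal K(\alpha)=\frac{\pi\sin(\alpha/2)}{\theta\sin(\pi\alpha/2\theta)}\,G\Big(1+\frac{\alpha}{2\theta}\Big)G\Big(1-\frac{\alpha}{2\theta}\Big).$$

**Theorem 1.2.** *For separated points $P_1,P_1',\dots,P_n,P_n'$,*
$$\mathbb E\prod_{k=1}^n\big(h(P_k)-h(P_k')\big)=\sum_{\text{pairings}}\ \prod_{\{k,l\}}\frac1{2\theta^2}\log\frac{d(P_k,P_l')\,d(P_k',P_l)}{d(P_k,P_l)\,d(P_k',P_l')}+O(L^{-\delta}).$$
*The sum runs over the pairings of $\{1,\dots,n\}$ and is empty for odd $n$.*

**Theorem 1.3.** *For separated $P,P'$, the variable $\theta\,(h(P)-h(P'))/\sqrt{\log L}$ converges in law to a standard Gaussian. With $\gamma_E$ Euler's constant,*
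$$\operatorname{Var}\big(h(P)-h(P')\big)=\frac{\log\big(L_*d(P,P')\big)+1+\gamma_E-\pi^2/6}{\theta^2}+\frac16+O(L^{-\delta}).$$

*Remark:* The free-fermion value of the stiffness corresponds to $\theta=\pi$, reached only as $\gamma\to\infty$. The KPZ regime is the limit $\theta\to0$. We do not treat points at equal macroscopic times, convergence in a space of distributions, or the case $r>1$.

Several ingredients are known.

- The eigenfunctions come from the Bethe ansatz [GS, DL], and their representation by cones goes back to Sasamoto [Sa].
- Proposition 5.1 is a form of the Cauchy identity of Motegi and Sakai [MS]. We derive it from the double cone.
- Multi-time formulas built from such identities were analysed in the KPZ regime by Prolhac [Pr] and by Baik and Liu [BL2].
- Summing low excitations to obtain conformal correlations is the form factor method of [KKMST, KM], where the control of the full series is left as a hypothesis.

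The main work here is to control the sum over all states, at every $\gamma>0$.

Sections 2 and 3 diagonalize the two models. Section 4 collects the analytic tools, and Section 5 computes the volume of the double cone. Section 6 gives the exact law of the heights, and Section 7 its asymptotics. Section 8 proves the theorems.

## 2. The conditioned exclusion model

Put $K=L-N$. Write the lifted positions as $\lambda_j+j$, so that the state space is
$$\Omega=\{\lambda\in\mathbb Z^{\mathbb Z}:\ \lambda_j\le\lambda_{j+1},\ \lambda_{j+N}=\lambda_j+K\}.$$
Set $|\lambda|=\lambda_1+\dots+\lambda_N$. Throughout,
$$u=1+w,\qquad q(w)=w^Nu^K,\qquad \ell(w)=\log(u/w).$$

A *state* is a set $W$ of $N$ distinct roots of $q(w)=Y$, for some $Y\neq0$. We associate to it
$$\Psi_W(\lambda)=\det\big(w^ju^{\lambda_j}\big),\qquad\Psi^*_W(\lambda)=\det\big(w^{-j}u^{-\lambda_j}\big),\qquad w\in W,\ 1\le j\le N,$$
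and the numbers
$$\hat Y=(-1)^{N-1}Y,\qquad U_W=\prod_Wu,\qquad D_W=\hat Y\prod_W\frac uw .$$
Neither function vanishes identically, since at $\lambda_1=\dots=\lambda_N=0$ each is a Vandermonde determinant.

Let $\mathcal B=\{\mu:0\le\mu_1\le\dots\le\mu_N\le K\}$. The height at $x$ equals $n$ exactly when $\lambda_{n+j}=x-n+\mu_j$, $1\le j\le N$, for some $\mu\in\mathcal B$. Column $j+N$ of $\Psi_W$ is $Y$ times column $j$. Hence on this event
$$\Psi_W(\lambda)=U_W^{x}D_W^{-n}\,\Psi_W(\mu),\qquad\Psi^*_W(\lambda)=U_W^{-x}D_W^{n}\,\Psi^*_W(\mu).\tag{2.1}$$

The generator of TASEP is $\sum_j1_{\lambda_j<\lambda_{j+1}}\nabla_j$, where $\nabla_j$ is the forward difference in $\lambda_j$. The operator $\nabla_j$ multiplies column $j$ of $\Psi_W$ by $w$. If $\lambda_j=\lambda_{j+1}$, the result is proportional to the cyclically next column. So the indicators can be dropped, and the semigroup $\mathcal P_t$ on $\Omega$ satisfies
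$$\mathcal P_t\Psi_W=\Lambda_W^t\Psi_W,\qquad\Lambda_W=\exp\sum_Ww.\tag{2.2}$$
The reflection $\lambda_j\mapsto-\lambda_{N+1-j}$ transposes $\mathcal P_t$. Thus $\Psi^*_W$ is a left eigenfunction with the same eigenvalue.

We use the following completeness relation. It is Proposition 5.1 of Baik and Liu [BL1] at time zero, expanded by Cauchy–Binet. For $\lambda,\lambda'\in\Omega$,
$$1_{\lambda=\lambda'}=\oint\frac{dY}{2\pi iY}\sum_W\Psi_W(\lambda)\Psi_W^*(\lambda')\prod_{w\in W}\frac{w}{L(w+\rho)}.\tag{2.3}$$
The contour is any circle about $0$ on which the roots are simple.

The only nonzero critical value of $q$ is $q(-\rho)$, of modulus $R(0)^L$. Therefore $\zeta(w)=w^\rho u^{1-\rho}$ maps $\{|\zeta(w)|>R(0)\}$ conformally onto the exterior of a disc. For $R>R(0)$ define $w(p)$ by $\zeta(w(p))=Re^{ip}$. This function is analytic and $2\pi$-periodic in a strip, and
$$w(-p)=\overline{w(p)}\ \ (p\in\mathbb R),\qquad\frac{dw}{dp}=\frac{iwu}{w+\rho}.$$
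Moreover $\operatorname{Im}w(p)>0$ for $0<p<\pi$.

The triangle $(-1,0,w_F)$ has angles $\rho\theta$ at $-1$ and $(1-\rho)\theta$ at $0$. So, for $R=R(\theta)$ and $p_F=\pi\rho$,
$$w(p_F)=w_F,\qquad\arg(1+w_F)=\rho\theta,\qquad\operatorname{Im}\ell(w_F)=\theta-\pi.\tag{2.4}$$

For $\hat Y=R^Le^{2\pi i\phi}$, the roots are $w\big(2\pi(k+\phi)/L\big)$, with *indices* $k\in\frac{N-1}2+\mathbb Z$ modulo $L$. The *sea* $W(\phi)$ consists of the roots with $|k|<N/2$. A subscript $0$ refers to $W_0=W(0)$.

**Lemma 2.1.** *For large $L$ there is $R=R(\theta)+O(L^{-2})$ with $D_0=e^{\gamma L}$. For this $R$, the functions $e^{-\gamma|\lambda|}\Psi_0$ and $e^{\gamma|\lambda|}\Psi_0^*$ are, up to constants, the Perron vectors of the tilted generator on the ring.*

*Proof:* By conjugation symmetry $D_0>0$. The number $\gamma_L(R)=L^{-1}\log D_0$ is a midpoint Riemann sum for
$$\gamma_\infty(R)=\log R+\frac1{2\pi}\int_{-p_F}^{p_F}\ell\,dp=\frac1{2\pi\rho}\int_{-p_F}^{p_F}\log u\,dp .$$
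Write $R=R(\vartheta)$. On functions of $\zeta$ we have $d/d\log R=-i\,d/dp$, so (2.4) gives $d\gamma_\infty/d\log R=\vartheta/\pi$. As $R\downarrow R(0)$, the arc closes into a loop about $0$, and the last integral tends to $-i\oint\log u\,d\log\zeta=0$. So $\gamma_\infty$ is the right side of (1.1), and the required $R$ exists.

Now fix $L$ and let $R>R(0)$ vary. By (2.1), $e^{-\gamma_L(R)|\lambda|}\Psi_0$ does not depend on the labelling. It is therefore an eigenvector of the generator tilted by $\gamma_L(R)$, and it is real up to a constant.

As $R\to\infty$, it becomes proportional to $\prod_{i<j}\sin\frac\pi L(\lambda_j+j-\lambda_i-i)>0$. So it is the Perron vector for large $R$. The Perron eigenvalue is simple and depends continuously on $R$. Hence the set of $R$ for which this holds is open and closed, and it is all of $(R(0),\infty)$. The left vector has the same eigenvalue. ∎

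From now on $R$ has this value, and $\theta,w_F,j,c,L_*$ are computed from it. This changes them by a relative $O(L^{-2})$, which does not affect the theorems.

By Perron–Frobenius, the law of model I at times $t_1<\dots<t_m$, modulo relabelling, is
$$\frac{\Psi_0^*(\lambda^1)\,\mathcal P_{t_2-t_1}(\lambda^1,\lambda^2)\cdots\mathcal P_{t_m-t_{m-1}}(\lambda^{m-1},\lambda^m)\,\Psi_0(\lambda^m)}{\mathcal N\,\Lambda_0^{t_m-t_1}},\qquad\mathcal N=\sum_{\mu\in\mathcal B}\Psi_0^*(\mu)\Psi_0(\mu).\tag{2.5}$$

## 3. The five-vertex model

From one row to the next, $\lambda$ moves to $\lambda'$ with $\lambda_{j-1}\le\lambda'_j\le\lambda_j$. A particle that moves by $n\ge1$ has weight $r^2b^n$. Let $\mathcal P_1$ be this kernel with $b$ replaced by $1+\sigma=1/(1-r^2)$, and let $\mathcal P_t=\mathcal P_1^t$. The true transfer matrix is $\mathcal P_1(\lambda,\lambda')e^{\gamma(|\lambda'|-|\lambda|)}$, which is the same tilt as in model I.

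Summing a geometric series over $\lambda_j'$ replaces column $j$ of $\Psi_W$ by
$$\frac w{w-\sigma}\Big(w^ju^{\lambda_j}-\sigma(1+\sigma)^{\lambda_j-\lambda_{j-1}}\,w^{j-1}u^{\lambda_{j-1}}\Big).$$
Column $0$ is $Y^{-1}$ times column $N$, so this is a cyclic bidiagonal column operation. It follows that $\mathcal P_1\Psi_W=\Lambda_W\Psi_W$, with
$$\Lambda_W=\Big(1-\frac{q(\sigma)}Y\Big)\prod_{W}\frac w{w-\sigma}=\frac1{\hat Y}\prod_{w\in W}w\prod_{w\in W^c}(\sigma-w).\tag{3.1}$$
Here $W^c$ is the set of the other $K$ roots. The last form remains valid when $\sigma$ is a root.

The same reflection as before gives the left eigenfunctions. By Lemma 2.1, $\Psi_0$ and $\Psi_0^*$ have constant phase, so they give the Perron vectors here too. Thus (2.5) also holds for model II.

## 4. Notations, sum rules and determinant identities

### 4.1 Basic notations

The symbol $\tilde O$ means $O$ up to a power of $\log L$. Constants $C,c_0>0$ may change from line to line.

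Let $|\operatorname{Re}\phi|\le\frac12$, with $\operatorname{Im}\phi$ bounded. A state $W$ differs from $W(\phi)$ by $n(W)$ *particles* (added roots) and as many *holes* (removed roots). Its *energy* $\mathcal E(W)$ is the sum of the cyclic distances from their indices to $\{\pm N/2\}$. Since the indices are distinct,
$$n(W)\le C\sqrt{\mathcal E(W)},\qquad\#\{W:\mathcal E(W)\le E\}\le e^{C\sqrt E}.\tag{4.1}$$

Call $W$ *low* if $\mathcal E(W)\le\log^3L$. A low state is described uniquely by $\Phi=\phi+s$, with $s\in\mathbb Z$, and two partitions $\kappa^\pm$. One starts from $W(\Phi)$, raises the $i$-th highest index by $\kappa_i^+$, and lowers the $i$-th lowest index by $\kappa_i^-$. Then $\mathcal E(W)=s^2+|\kappa^+|+|\kappa^-|$.

### 4.2 Sum rules and the dispersion relation

Let $F(p)$ be analytic near $[-p_F,p_F]$, and let $W$ be low. The midpoint rule and Taylor's formula give
$$\sum_WF-\sum_{W_0}F=\Phi\,\big(F(p_F)-F(-p_F)\big)+\frac{2\pi}L\big(F'(p_F)E^+-F'(-p_F)E^-\big)+\tilde O(L^{-2}),\tag{4.2}$$
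where $E^\pm=|\kappa^\pm|+\Phi^2/2$. In particular, by (2.4),
$$\log(D_W/D_0)=2i\theta\Phi+\tilde O(L^{-1}).\tag{4.3}$$

In model I, $\log(\Lambda_W/\Lambda_0)$ is given by (4.2) with $F=f(w(p))$.

In model II, use the last form of (3.1). Apply (4.2) to $\log w$ on the sea, and its analogue to $\log(\sigma-w)$ on the complementary arc. Both functions are analytic there. The first-order terms add up to
$$2i\Phi\arg w_F-2i\Phi\big(\arg(w_F-\sigma)-\pi\big)-2\pi i\Phi=2i\Phi\operatorname{Im}f(w_F).$$
So the right side of (4.2) with $F=f(w(p))$ is correct in model II as well.

Put $g(p)=f(w(p))-j\,\ell(w(p))$. Then $c=-g'(p_F)$. The next lemma is what makes the sum over states converge.

**Lemma 4.1.** *$\operatorname{Re}g'(p)<0$ for $0<p<\pi$. In particular $\operatorname{Re}c>0$.*

*Proof:* Let $s=\log|u/w|$. Then $ds/dp=-\operatorname{Im}w/|w+\rho|^2<0$, and
$$|w|=Re^{-(1-\rho)s},\qquad|u|=Re^{\rho s}.$$
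We must show that $d\operatorname{Re}g/ds>0$. By the weighted arithmetic–geometric mean inequality, for $a_1,a_2>0$,
$$a_1|w|^2+a_2|u|^2\ge R^2\Big(\frac{a_1}\rho\Big)^\rho\Big(\frac{a_2}{1-\rho}\Big)^{1-\rho}.\tag{4.4}$$
Let $\eta(x)=\log(x/\sin x)$. It is increasing and convex on $[0,\pi)$, and $\eta(0)=0$. With $\theta_1=\rho\theta$ and $\theta_0=(1-\rho)\theta$, we have
$$\varrho:=\log\frac R{R(0)}=\eta(\theta)-\rho\,\eta(\theta_1)-(1-\rho)\,\eta(\theta_0).$$

*Model I.* Since $2\operatorname{Re}w=|u|^2-|w|^2-1$, the derivative equals
$$(1-\rho)|w|^2+\rho|u|^2-j\ \ge\ \rho(1-\rho)\big(e^{2\varrho}-e^{\eta(\theta)-\eta(\theta_0)-\eta(\theta_1)}\big).$$
The difference of the two exponents is $\eta(\theta)+(1-2\rho)\big(\eta(\theta_1)-\eta(\theta_0)\big)$, which is positive.

*Model II.* Here $j=-\psi/\theta$, where $\psi\in(0,\theta_0)$ is the angle of the triangle $(0,\sigma,w_F)$ at $w_F$. We use
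$$|w-\sigma|^2=(1+\sigma)|w|^2-\sigma|u|^2+\sigma(1+\sigma).$$
It shows that the derivative is a positive multiple of
$$\frac{\psi}{\sigma}|w|^2+\frac{\theta-\psi}{1+\sigma}|u|^2-(\theta_0-\psi).$$
By the law of sines,
$$\sigma=\frac{|w_F|\sin\psi}{\sin(\theta_0-\psi)},\qquad1+\sigma=\frac{|1+w_F|\sin(\theta-\psi)}{\sin(\theta_0-\psi)}.$$
So (4.4) bounds the first two terms below by
$$(\theta_0-\psi)\exp\big(\varrho+\rho\,\eta(\psi)+(1-\rho)\,\eta(\theta-\psi)-\eta(\theta_0-\psi)\big).$$
The exponent is at least $\varrho-\rho\,\eta(\theta_0)=\eta(\theta)-\rho\,\eta(\theta_1)-\eta(\theta_0)$. This is positive because $\eta$ is superadditive. ∎

### 4.3 Toeplitz minors

For two sets $\mathbf k,\mathbf k'$ of $N$ indices, listed in decreasing order, and $\nu\notin\mathbb Z$, put
$$T_\nu(\mathbf k,\mathbf k')=\det\Big(\frac{\sin\pi\nu}{\pi(k-k'+\nu)}\Big).$$
Let $s_{\kappa/\tau}[\nu]$ be the skew Schur function with all power sums $\mathsf p_n$ set equal to $\nu$. Define
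$$F_\nu(\kappa,\kappa')=\sum_\tau s_{\kappa/\tau}[\nu]\,s_{\kappa'/\tau}[-\nu]=\langle s_\kappa,V_\nu s_{\kappa'}\rangle,\qquad V_\nu=e^{\nu\sum\mathsf p_n/n}\,e^{-\nu\sum\mathsf p_n^\perp/n}.$$

Commuting the exponentials gives, for $|z_i|<1$ and $\kappa_0=\kappa_m=\emptyset$,
$$\sum_{\kappa_1,\dots,\kappa_{m-1}}\ \prod_{i=1}^mF_{\nu_i}(\kappa_i,\kappa_{i-1})\prod_{i=1}^{m-1}z_i^{|\kappa_i|}=\prod_{k<l}(1-z_k\cdots z_{l-1})^{\nu_k\nu_l}.\tag{4.5}$$
For $0<t<1$ one also has [M, Ch. I.5, Examples]
$$\sum_{\kappa,\tau}t^{2|\kappa|}\,|s_{\kappa/\tau}[\nu]|^2=\prod_n(1-t^{2n})^{-1}\exp\sum_n\frac{|\nu|^2t^{2n}}{n(1-t^{2n})}.$$
By Cauchy–Schwarz, this implies
$$|F_\nu(\kappa,\kappa')|\le t^{-|\kappa|-|\kappa'|}\,e^{C_t(1+|\nu|^2)}.\tag{4.6}$$

The next lemma is close to results of [BD, CO, KM]. We prove it in the form we need.

**Lemma 4.2.** *Let $\mathbf k,\mathbf k'$ be obtained from $\{|k|<N/2\}$ by the partitions $\kappa^\pm$ and $\kappa'^\pm$. If their sizes and $|\nu|$ are $\tilde O(1)$, then*
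$$T_\nu(\mathbf k,\mathbf k')=G(1+\nu)G(1-\nu)N^{-\nu^2}F_\nu(\kappa^+,\kappa'^+)\,F_{-\nu}(\kappa^-,\kappa'^-)\,\big(1+\tilde O(L^{-1})\big).$$

*Proof:* Step 1. For empty partitions, Cauchy's determinant formula gives $\prod_{n\ge1}(1-\nu^2/n^2)^{\min(n,N)}$. The claim then follows from
$$G(1+\nu)G(1-\nu)=e^{-(1+\gamma_E)\nu^2}\prod_{n\ge1}(1-\nu^2/n^2)^ne^{\nu^2/n}.$$

Step 2. Move the $\tilde O(1)$ displaced indices one at a time in Cauchy's product. Pair the other row and column indices by rank. A pair at distance $n$ from the moved index contributes a factor $1+\tilde O(n^{-2})$ for large $n$. So the pairs at distance more than $N/3$ contribute $1+\tilde O(1/N)$ in total.

Hence the ratio to the empty case is
$$\hat F_\nu(\kappa^+,\kappa'^+)\,\hat F_{-\nu}(\kappa^-,\kappa'^-)\,\big(1+\tilde O(1/N)\big),$$
where $\hat F_\nu$ does not depend on $N$. The second factor comes from the symmetry $(k,k',\nu)\mapsto(-k,-k',-\nu)$.

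With $\mathrm{ct}$ denoting the content of a cell, Cauchy's product also gives
$$\hat F_\nu(\kappa,\emptyset)=\lim_{N\to\infty}s_\kappa(1^N)\prod_{\square\in\kappa}\frac{\nu+\mathrm{ct}(\square)}{N+\nu+\mathrm{ct}(\square)}=s_\kappa[\nu].$$
Likewise $\hat F_\nu(\emptyset,\kappa)=s_\kappa[-\nu]$.

Step 3. The entries of $T_\nu$ depend only on $k-k'$. Therefore, for $n\ge1$,
$$\sum_iT_\nu(\mathbf k+ne_i,\mathbf k')=\sum_iT_\nu(\mathbf k,\mathbf k'-ne_i).$$
Take $\kappa^-=\kappa'^-=\emptyset$, let $N\to\infty$, and extend $\hat F_\nu$ bilinearly to symmetric functions. By the Murnaghan–Nakayama rule,
$$\hat F_\nu(\mathsf p_ns_\kappa,s_{\kappa'})=\hat F_\nu(s_\kappa,\mathsf p_n^\perp s_{\kappa'})+\nu\,\hat F_\nu(s_\kappa,s_{\kappa'}).$$
The last term comes from the moves at the lower end, since $\hat F_{-\nu}(1,\mathsf p_n)=\nu$. The function $F_\nu$ satisfies the same recursion and has the same values at $\kappa=\emptyset$. So $\hat F_\nu=F_\nu$. ∎

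## 5. The volume of the double cone

For states $W,W'$ belonging to values $Y\ne Y'$, define
$$C(W,W')=\det\Big(\frac{wu}{L(w+\rho)}\cdot\frac{Y/Y'-1}{w-w'}\Big)_{w\in W,\ w'\in W'}.$$

**Proposition 5.1.**
$$\sum_{\mu\in\mathcal B}\Psi^*_{W'}(\mu)\Psi_W(\mu)=C(W,W')\,\frac{1-D_{W'}/D_W}{1-Y'/Y}\prod_{w\in W}\frac{L(w+\rho)}w.\tag{5.1}$$

*Proof:* In Steps 1–3 the variables $w,w'$ are arbitrary. The identity obtained is rational, so we may assume $|u|,|u'|>1$.

Step 1. *The two cones.* Consider the integer arrays $\xi^{(j)}=(\xi^{(j)}_0,\dots,\xi^{(j)}_{N-j})$, $1\le j\le N$, with
$$\xi_0^{(j)}=\mu_j,\qquad\xi^{(j)}_l\le\xi^{(j+1)}_l\le\xi^{(j)}_{l+1}.$$
They form a cone with lower edge $\mu$. Weight each array by $\det\big(v^{\xi_l^{(1)}+l}\big)_{0\le l<N}$, where $v=1/u'$.

Summing over $\xi^{(1)}_l$, for $l\ge1$, turns column $l$ into
$$\frac v{1-v}\big(v^{\xi^{(2)}_{l-1}+l-1}-v^{\xi^{(2)}_l+l}\big).$$
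The second term is absent for $l=N-1$, and column operations remove it for the other $l$. Now iterate, using $v/(1-v)=1/w'$. The weighted volume of the cone is $\Psi^*_{W'}(\mu)\prod w'$.

By reflection, consider the interlacing arrays $\chi^{(j)}=(\chi_0^{(j)},\dots,\chi_{j-1}^{(j)})$ with upper edge $\chi^{(j)}_{j-1}=\mu_j$. With weight $\det\big(u^{\chi^{(N)}_l+l-N+1}\big)$, this cone has volume $\Psi_W(\mu)\prod w^{-N}$.

Step 2. *Gluing.* Concatenate $\chi^{(j)}$ and $\xi^{(j)}$ along their common entry $\mu_j$. This gives $N$ levels $z^{(j)}$, each with $N$ entries. The conditions of the two cones together say exactly that
$$z_l^{(j+1)}\le z_l^{(j)}\le z_{l+1}^{(j+1)}.$$
This is the double cone. Put $X_l=z^{(1)}_l+l$ and $X'_l=z_l^{(N)}+l$. The condition $\mu\in\mathcal B$ says that all $X_l\ge0$ and all $X_l'<L$.

Given $X$ and $X'$, the number of arrays is $\det(\mathsf h_{X_l-X'_{l'}})$, where $\sum_n\mathsf h_nt^n=(1-t)^{1-N}$. This is the Gessel–Viennot count of [AvM, Section 7].

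Step 3. *Summing over the end levels.* By Cauchy–Binet, applied twice, the weighted volume of the double cone is the determinant with entries
$$\sum_{X\ge0,\ X'<L}u'^{-X}\,\mathsf h_{X-X'}\,u^{X'-N+1}=\frac{u^{1-N}u'}{w-w'}\Big[\Big(\frac u{u'}\Big)^L\Big(\frac{u'}{w'}\Big)^{N-1}-\Big(\frac uw\Big)^{N-1}\Big].$$
To get this, sum over $X'$ at fixed $X-X'$. Multiplying the entries by $w^N/w'$, we find that the left side of (5.1) equals
$$\det\Big(\frac{w\,\big(w^{N-1}u^{K+1}-w'^{N-1}u'^{K+1}\big)}{q(w')\,(w-w')}\Big).$$

Step 4. Now let $q(w)=Y$ and $q(w')=Y'$, and put $y=Y/Y'$. The entry becomes
$$\frac{(y-1)u}{w-w'}-\frac1{w'}.$$
Let $\mathsf C=\big(\frac1{w-w'}\big)$. Bordering $\mathsf C$ by a row at $w=0$ and a column at $w'=-1$, Cauchy's formula gives
$$\sum_{w,w'}\frac1{w'}(\mathsf C^{-1})_{w'w}\frac1u=\prod\frac wu\prod\frac{u'}{w'}-1=y\,\frac{D_{W'}}{D_W}-1.$$
The formula for a rank-one perturbation of a determinant now yields (5.1). ∎

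Take $W'=W_0$ and $W=W(\phi)$, and let $\phi\to0$. Then $C(W,W')\to1$, and so
$$\mathcal N=\tilde\theta\prod_{W_0}\frac{L(w+\rho)}w,\qquad\tilde\theta=\frac{d\gamma_L}{d\log R}=\frac\theta\pi+O(L^{-2}).\tag{5.2}$$

## 6. The multi-time distribution

Order the points by time. Write $\Delta x_i=x_{i+1}-x_i$ and $\Delta t_i=t_{i+1}-t_i$.

**Proposition 6.1.** *The probability that $H(P_{i+1})-H(P_i)=n_i$ for $1\le i<m$ is*
$$\frac1{\tilde\theta}\int d\phi_1\cdots d\phi_{m-1}\sum_{W_1,\dots,W_{m-1}}\ \prod_{i=1}^mC(W_i,W_{i-1})\frac{1-D_{i-1}/D_i}{1-Y_{i-1}/Y_i}\ \prod_{i=1}^{m-1}\mathcal W_i.\tag{6.1}$$
*Here $W_m=W_0$, the state $W_i$ belongs to $\hat Y_i=R^Le^{2\pi i\phi_i}$, and*
$$\mathcal W_i=(\Lambda_i/\Lambda_0)^{\Delta t_i}\,(U_i/U_0)^{-\Delta x_i}\,(D_i/D_0)^{n_i}.$$
*The variable $\phi_i$ runs over $[-\frac12,\frac12]+\sqrt{-1}\,i\beta$, for any real $\beta\ne0$ of bounded size.*

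*Proof:* Apply $\mathcal P_t$ to (2.3) and insert the result in (2.5). By (2.1), the sum over $\lambda^i$ with prescribed height at $x_i$ is a monomial in $U_i/U_{i-1}$ and $D_i/D_{i-1}$ times the left side of (5.1). The products over $w$ in (2.3), (5.1) and (5.2) cancel. ∎

For tails we need a cumulative version with $m=2$. Let $J^\pm(n)$ be (6.1) with the factor $1-D_1/D_0$ removed, taken on a circle with $|Y_1|>|Y_0|$ for $J^+$ and $|Y_1|<|Y_0|$ for $J^-$.

**Corollary 6.2.** *We have*
$$\mathbb P\big(H(P_2)-H(P_1)\ge n\big)=J^-(n),\qquad\mathbb P\big(H(P_2)-H(P_1)<n\big)=-J^+(n).$$

*Proof:* By (6.1), the probability of the value $n$ is $J^\pm(n)-J^\pm(n+1)$. It remains to show that $J^\pm(n)\to0$ as $n\to\mp\infty$.

The sum over $W_1$ is a single-valued function of $Y_1$. Near the critical value $Y_c=q(-\rho)$, each term is $O(|Y_1-Y_c|^{-1/2})$. Indeed, if both colliding roots belong to $W_1$, the two Cauchy determinants vanish and compensate the poles. So the sum is holomorphic on $\mathbb C\setminus\{0,Y_0\}$.

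As $Y_1\to0$, there are $N$ roots with $|w|\sim|Y_1|^{1/N}$ and $K$ roots with $|u|\sim|Y_1|^{1/K}$. Hence $\limsup\max_W|D_W|\le1<D_0$. As $Y_1\to\infty$, all $|D_W|\to\infty$. Shrinking or enlarging the circle gives the claim. ∎

## 7. Asymptotics of the distribution

Write $n_i=\rho\Delta x_i-j\Delta t_i+a_i$, and fix
$$\delta_1=\frac1{100m},\qquad A=L^{\delta_1/4m}.$$
For $\Phi\in\mathbb C^{m-1}$ put $\Phi_0=\Phi_m=0$ and $\nu_k=\Phi_k-\Phi_{k-1}$. Define
$$\Xi(\Phi)=\Big(\frac\theta\pi\Big)^{m-1}\prod_{k=1}^m\mathcal K(2\theta\nu_k)L_*^{-\nu_k^2}\prod_{k<l}d(P_k,P_l)^{2\nu_k\nu_l}.$$
Let $\omega$ be a smooth function on $\mathbb R^{m-1}$, equal to $1$ on $[-\frac18,\frac18]^{m-1}$ and supported in $[-\frac14,\frac14]^{m-1}$.

**Proposition 7.1.** *We have $\mathbb P(\max|a_i|>A)\le L^Ce^{-2\theta A}$. Uniformly for $\max|a_i|\le A$, the probability of the value $a$ is*
$$\mathbb P(a)=\int_{\mathbb R^{m-1}}\omega(\Phi)\,\Xi(\Phi)\,e^{2i\theta\,\Phi\cdot a}\,d\Phi+O(L^{-\delta_1}).\tag{7.1}$$

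*Proof:* In Steps 1 and 2 we assume $|a_i|\le A+1$ and $1/A\le|\beta|\le1$. The denominators $1-Y_{i-1}/Y_i$ then have modulus at least $c_0/A$.

Step 1. *Low states.* Suppose that all $W_i$ are low, with data $(\Phi_i,\kappa_i^\pm)$. Apply the sum rules of Section 4.2 to the three factors of $\mathcal W_i$. By (2.4), the first-order terms add up to
$$2i\Phi_i\big(\Delta t_i\operatorname{Im}f(w_F)-\rho\theta\Delta x_i+\theta n_i\big)=2i\theta\Phi_ia_i.$$
The second-order terms involve the function
$$\Delta t_i\,g-\Delta x_i\log\zeta+a_i\ell,\tag{7.2}$$
whose derivative at $p_F$ is $-c\Delta t_i-\sqrt{-1}\,\Delta x_i+O(A)$. Put $z_i=\exp\big(-2\pi(c\Delta t_i+\sqrt{-1}\,\Delta x_i)/L\big)$. By Lemma 4.1 and separation, $|z_i|\le e^{-c_0}$. We obtain
$$\mathcal W_i=e^{2i\theta\Phi_ia_i}\,|z_i|^{\Phi_i^2}\,z_i^{|\kappa_i^+|}\,\bar z_i^{\,|\kappa_i^-|}\,\big(1+\tilde O(A/L)\big).\tag{7.3}$$

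Next we compare the Cauchy determinants in $w$ with those in $p$. The function
$$B(p,p')=\log\frac{w(p)-w(p')}{p-p'}$$
is analytic near $[-p_F,p_F]^2$. Let $\mathfrak m_i$ be the counting measure of the momenta $p$ of $W_i$, minus that of $W_{i-1}$. By Cauchy's formula, the ratio of the two determinants is $\exp\big(\frac12\iint B\,d\mathfrak m_id\mathfrak m_i\big)$, times a factor $e^{-B(p,p)/2}$ for each momentum of either state.

Each state occurs twice in the product over $i$. So the diagonal factors cancel the factors $dw/dp=iwu/(w+\rho)$ contained in $C$. The entries that remain are
$$e^{i\pi\nu_i}\frac{\sin\pi\nu_i}{\pi(k-k'+\nu_i)},$$
and the exponential factors cancel because $\sum\nu_i=0$.

Applying (4.2) in each variable gives
$$\tfrac12\iint B\,d\mathfrak m_id\mathfrak m_i=\tfrac12\nu_i^2\big(B(p_F,p_F)+B(-p_F,-p_F)-2B(p_F,-p_F)\big)+\tilde O(L^{-1}).$$
The main term equals $\nu_i^2\log(N/L_*)$. Lemma 4.2 therefore gives
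$$\prod_{i=1}^mC(W_i,W_{i-1})=\prod_{i=1}^mG(1+\nu_i)G(1-\nu_i)L_*^{-\nu_i^2}F_{\nu_i}(\kappa_i^+,\kappa_{i-1}^+)F_{-\nu_i}(\kappa_i^-,\kappa_{i-1}^-)\,\big(1+\tilde O(L^{-1})\big).\tag{7.4}$$
Finally, by (4.3),
$$\prod_{i=1}^m\frac{1-D_{i-1}/D_i}{1-Y_{i-1}/Y_i}=\prod_{i=1}^m\frac{\sin\theta\nu_i}{\sin\pi\nu_i}+\tilde O(A^m/L).\tag{7.5}$$

We now bound the absolute values. We have $|\nu_i|=\tilde O(1)$ and
$$\log|G(1+\nu)G(1-\nu)|\le C(1+|\nu|^2)\log(2+|\nu|).$$
Use (4.6) with $t$ close to $1$. At fixed $\Phi$, the sum over partitions of the absolute values of the terms is at most
$$A^m\,L^{C\beta^2+o(1)}\,L^{-(1-o(1))\sum_k(\operatorname{Re}\nu_k)^2}\,\big|e^{2i\theta\Phi\cdot a}\big|.\tag{7.6}$$

Step 2. *The other states.* We claim that for arbitrary states
$$\Big|\prod_{i=1}^mC(W_i,W_{i-1})\Big|\le L^{C(1+\sum_in(W_i))}.\tag{7.7}$$
For seas this follows from (7.4).

In general, let $W,W'$ be consecutive states, with seas $S,S'$. Let $Q^+$ consist of the particles of $W$ and the holes of $W'$. Let $Q^-$ consist of the holes of $W$ and the particles of $W'$. Cauchy's formula gives
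$$\Big|\det_{W\times W'}\frac1{w-w'}\Big|=\Big|\det_{S\times S'}\frac1{w-w'}\Big|\cdot\Big|\det_{Q^+\times Q^-}\frac1{w-w'}\Big|\cdot\frac{\prod_{v\in Q^+}|\Pi(v)|}{\prod_{v\in Q^-}|\Pi(v)|}.$$
Here $\Pi(v)=\prod_{w\in S}(v-w)\big/\prod_{w'\in S'}(v-w')$, with vanishing factors omitted.

Distinct roots of the two families are at distance at least $L^{-2}$. So Hadamard's inequality bounds the second determinant by $L^{C|Q^+|}$. In $\Pi(v)$, pair the roots of $S$ and $S'$ that have the same index. A pair at a large index distance $n$ from $v$ contributes $1+O(1/n)$, and there are only boundedly many other pairs. Hence $L^{-C}\le|\Pi(v)|\le L^C$. The remaining factors of $C(W,W')$, and the ratios $D_{i-1}/D_i$, change by a bounded factor for each particle–hole pair. This proves (7.7).

Now consider $\mathcal W_i$. Replacing a hole by a particle multiplies $|\mathcal W_i|$ by the exponential of the change in the real part of (7.2). The term $\log\zeta$ does not contribute.

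By Lemma 4.1, a particle at index distance $n$ from $\pm N/2$ satisfies
$$e^{\operatorname{Re}g-\operatorname{Re}g(p_F)}\le1-c_0n/L+C/L.$$
For a hole, the reciprocal satisfies the same bound. In model II this remains true near $w=\sigma$, since $|e^{-g}|$ is Lipschitz there. The term $a_i\ell$ contributes only $O(A(n+1)/L)$ to the exponent. Since $\Delta t_i\asymp L$, comparison with (7.3) for the sea gives
$$|\mathcal W_i|\le\big|e^{2i\theta\phi_ia_i}\big|\,\exp\big(C+Cn(W_i)-c_0\,\mathcal E(W_i)\big).$$

Combine this with (7.7) and (4.1). Each state carries a factor at most $\exp\big(C\sqrt{\mathcal E}\log L-c_0\mathcal E\big)$, apart from an overall $L^C$. So the terms of (6.1) in which some state is not low add up to at most
$$e^{-c_0\log^3L}\,\big|e^{2i\theta\phi\cdot a}\big|.\tag{7.8}$$

Step 3. *Tails.* The estimates (7.6) and (7.8) also hold for the integrands of $J^\pm$. Apply Corollary 6.2 to each pair of consecutive points, with $A\le|a|\le A+1$ and $\beta=\operatorname{sign}a$. The choice $\beta=1$ is a circle with $|Y_1|<|Y_0|$, and $\beta=-1$ is one with $|Y_1|>|Y_0|$, as the corollary requires. This gives the first assertion.

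Step 4. *The main term.* Take $\beta=1/A$, so that $e^{2i\theta\Phi\cdot a}$ is bounded. By (7.8), only low states matter. By (7.6), the error terms in (7.3)–(7.5) contribute at most $A^{m+1}L^{-1+o(1)}$.

We have $\sum_k(\operatorname{Re}\nu_k)^2\ge\max_i(\operatorname{Re}\Phi_i)^2/m$. So the region where some $|\operatorname{Re}\Phi_i|>\frac18$ contributes at most $A^mL^{-1/(64m)+o(1)}$. Both errors are $O(L^{-\delta_1})$.

In the remaining region, (4.6) allows us to extend the sums to all partitions. We evaluate them by (4.5). Put $z_{kl}=z_k\cdots z_{l-1}$, and note that $\Phi_i^2=-\sum_{k\le i<l}\nu_k\nu_l$. The result is
$$\prod_i|z_i|^{\Phi_i^2}\prod_{k<l}|1-z_{kl}|^{2\nu_k\nu_l}=\prod_{k<l}\big|z_{kl}^{-1/2}-z_{kl}^{1/2}\big|^{2\nu_k\nu_l}=\prod_{k<l}d(P_k,P_l)^{2\nu_k\nu_l}.$$
Together with (5.2), this shows that the integrand is $\Xi(\Phi)e^{2i\theta\Phi\cdot a}$, up to the errors already counted.

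The function $\Xi$ is analytic in this region. It is $O(L^{-1/(64m)})$ when $\frac18\le\max|\operatorname{Re}\Phi_i|\le\frac14$. We may therefore move the contours to the real axis and insert $\omega$. This gives (7.1). ∎

## 8. Identification with the free field

Let $\tilde{\mathbb P}(a)$ be the integral in (7.1). Every derivative of $\omega\Xi$ is $\tilde O(1)$. Hence $\tilde{\mathbb P}(a)=\tilde O(\|a\|^{-n})$ for every $n$, and the values $\max|a_i|>A$ are negligible for $\tilde{\mathbb P}$.

They are negligible for $\mathbb P$ too, even in moments. This follows from Proposition 7.1, Cauchy–Schwarz and a crude bound $\mathbb E|a_i|^n\le L^{Cn}$. In model II, this bound holds because $H$ is Lipschitz. In model I, the eigenvalue equation shows that the total jump rate of the conditioned process is at most $\log\Lambda_0+N\le CL$.

Summing the error in (7.1) over $\max|a_i|\le A$, we obtain
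$$\sum_a(1+\|a\|)^m\,\big|\mathbb P(a)-\tilde{\mathbb P}(a)\big|=O(A^{2m}L^{-\delta_1})=O(L^{-\delta_1/2}).\tag{8.1}$$

Put $\tilde h=H-\rho x+jt$. When $\sum\alpha_k=0$,
$$\sum_k\alpha_k\tilde h(P_k)=-\sum_i(\alpha_1+\dots+\alpha_i)\,a_i.$$
The vector $a$ runs over a translate of $\mathbb Z^{m-1}$. Since $\pi/\theta>1$ and $\omega$ is supported in $[-\frac14,\frac14]^{m-1}$, Poisson summation has a single nonzero term when $\alpha$ is small. It gives exactly
$$\sum_a\tilde{\mathbb P}(a)\,e^{i\sum_k\alpha_k\tilde h(P_k)}=\Big(\frac\pi\theta\Big)^{m-1}\Xi(\Phi),\qquad\nu_k=\frac{\alpha_k}{2\theta}.$$
The right side is the main term of (1.2). Call it $M(\alpha)$.

By (8.1), the characteristic function of $\tilde h$ and its derivatives up to order $m$ agree with those of $M$, up to $O(L^{-\delta_1/2})$. The gradient of $M$ at $0$ vanishes. So the increments of $\tilde h$ have means $O(L^{-\delta_1/2})$, and we may replace $\tilde h$ by $h$, at the cost of a power of $\log L$ in the errors.

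*Proof of Theorem 1.1:* Choose $\alpha_0$ so small that $M(\alpha)\ge c_0L^{-\delta_1/4}$. The additive error then becomes a relative error $O(L^{-\delta})$. ∎

*Proof of Theorem 1.2:* Take $m=2n$, give $P_k$ the charge $\alpha_k$ and $P_k'$ the charge $-\alpha_k$, and apply $\partial_{\alpha_1}\cdots\partial_{\alpha_n}$ to $M$ at $0$. The factors of $M$ that involve only one $\alpha_k$ are even and equal to $1$ at $0$, so they do not contribute. The remaining factor is
$$\exp\Big(-\sum_{k<l}\frac{\alpha_k\alpha_l}{2\theta^2}\log\frac{d(P_k,P_l')\,d(P_k',P_l)}{d(P_k,P_l)\,d(P_k',P_l')}\Big).$$
Its mixed derivative is $i^n$ times the stated sum over pairings. ∎

*Proof of Theorem 1.3:* Take $m=2$ and charges $\pm\alpha$, so that
$$M=\mathcal K(\alpha)^2\big(L_*d(P,P')\big)^{-\alpha^2/2\theta^2}.$$
Replacing $\alpha$ by $\theta\alpha/\sqrt{\log L}$ gives the Gaussian limit. The variance follows by differentiating twice at $0$, using
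$$\log\mathcal K(\alpha)=-\frac{\alpha^2}{24}-\frac{(1+\gamma_E-\pi^2/6)\,\alpha^2}{4\theta^2}+O(\alpha^4).\qquad∎$$
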